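# Singular Riemannian foliations of spheres and a Thorbergsson-type homogeneity theorem

Claude

*Autonomous unpublished manuscript*

*Mathematics Subject Classification.* 53C12, 53C40, 57S15

*Key words and phrases.* Singular Riemannian foliations, homogeneity, Riemannian submersions, orbit spaces, representations of compact Lie groups

**Abstract.** We prove that an irreducible singular Riemannian foliation of the unit sphere of $\mathbb R^N$ with closed leaves of dimension at most $d$ consists of the orbits of a compact group as soon as $N\ge 5d^2$. The existence of sections is not assumed. In the same range the foliation is determined up to congruence by any open piece of its leaf space. Without irreducibility, every foliation with closed leaves of dimension at most $d$ is obtained from a foliation of a space of dimension at most $5d^2$ and a representation. The proofs combine averaging over the leaves with a local rigidity theorem for Riemannian submersions, which also holds in Hilbert space.

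## 1. Introduction

A decomposition of a Riemannian manifold into connected submanifolds, the *leaves*, is a *singular Riemannian foliation* if the tangent spaces of the leaves are spanned by smooth vector fields tangent to the leaves, and if a geodesic perpendicular to one leaf is perpendicular to all leaves it meets. It is *homogeneous* if the leaves are the orbits of a group of isometries. The foliations of round spheres are the local models for all others. Among them are the families of parallel manifolds of isoparametric submanifolds, which are distinguished by the existence of sections.

Heintze, Liu and Olmos [HLO] showed that isoparametric submanifolds with flat sections in compact, simply connected, normal homogeneous spaces are level sets of eigenfunctions of the Laplacian. They saw in this a reason why the known examples are tied to representations. The description by eigenfunctions has since been extended to all foliations with closed leaves, by Lytchak and Radeschi [LR] on spheres and by Lin, Mendes and Radeschi [LMR] on normal homogeneous spaces. It leaves open the underlying question of when the leaves actually are the orbits of a representation.

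On spheres, answers are known under two kinds of assumptions. The first is the existence of sections. By Thorbergsson's theorem ([Th], see also [O]), a compact, full, irreducible isoparametric submanifold of euclidean space of codimension at least three is homogeneous, and Heintze and Liu [HL] proved the analogue in Hilbert space. The second is a strong restriction on the leaves. If they all have the same dimension, then the foliation is homogeneous or is the Hopf fibration $S^{15}\to S^8$ ([GG], [W], [LW]). If they have dimension at most three, then it is homogeneous by a theorem of Radeschi [R1]. On the other hand, Clifford systems yield inhomogeneous foliations of codimension one [FKM] and indecomposable ones of arbitrarily large codimension [R2]. To our knowledge there has been no general homogeneity theorem for singular foliations without sections whose leaves have dimension four or more.

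The purpose of this paper is to prove such a theorem for leaves of any dimension. We extend a singular Riemannian foliation of the unit sphere of a euclidean space $V$ with closed leaves to $V$ by homotheties, and call the result simply a *foliation of $V$*. A subspace is *saturated* if it is a union of leaves. The foliation is *irreducible* if $0$ and $V$ are the only saturated subspaces. For the orbits of a representation this is irreducibility in the usual sense. Our main result is the following (Theorems 5.2 and 5.4).

**Theorem** *Let $\mathcal F$ be an irreducible foliation of $V$ whose leaves have dimension at most $d$. If $\dim V\ge 5d^2$, then $\mathcal F$ is homogeneous. Two such foliations are congruent if their leaf spaces contain isometric non-empty open subsets.*

The second statement is of interest even for representations. The question to what extent an orbit space determines the representation was studied by Gorodski and Lytchak [GL], and Mendes [Me] proved that isometries in the identity component lift from the orbit space. In our range all isometries lift.

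Irreducibility cannot be dropped, since one may multiply the Hopf fibration of $S^{15}$ with a trivial factor, or twist it with a representation of $\mathrm{Spin}(9)$. It turns out that this is the only kind of thing that can happen (Theorem 6.1).

**Theorem** *Let $\mathcal F$ be any foliation of $V$ whose leaves have dimension at most $d$. Then there exist an orthogonal decomposition $V=V_0\oplus V_1$ with $\dim V_0\le 5d^2$, a foliation $\mathcal F_0$ of $V_0$, and a compact connected group $G\subset SO(V_0)\times SO(V_1)$ permuting the leaves of $\mathcal F_0$, such that the leaves of $\mathcal F$ are the sets $G\cdot(L_0\times\{w\})$ with $L_0\in\mathcal F_0$ and $w\in V_1$.*

Thus for each $d$ the classification of foliations with $d$-dimensional leaves is reduced to finitely many spheres and to representation theory. We do not expect the quadratic bound to be optimal. All irreducible inhomogeneous examples we know satisfy $\dim V\le 2d+2$. Our method says nothing if $\dim V<5d^2$, and in particular it does not reprove Thorbergsson's theorem.

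The proof has a local and a global part. In Section 3 we show that a Riemannian submersion with $d$-dimensional fibres, defined on an open subset of a euclidean or Hilbert space, is determined by its base if the components of its O'Neill tensor all have rank at least $3d$. The idea of assembling an isometry of $V$ from isometries of normal spaces comes from [O] and [HL], where it is carried out along the slices of an isoparametric submanifold. Here the normal spaces are glued along horizontal flats through regular points. The rank condition imitates Allendoerfer's type number for submanifolds [A].

In Section 4 we show that the rank condition can fail only if there is a saturated subspace of small dimension. This step uses the averaging operator of [LR] and the relation between basic quadratic forms and saturated subspaces, which is due to Mendes and Radeschi [MR2]. The theorems are deduced in Sections 5 and 6.

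## 2. Foliations and basic polynomials

Let $\mathcal F$ be a foliation of the euclidean space $V$. Its leaves are compact, connected and equidistant. In particular they depend continuously on their points with respect to the Hausdorff distance.

We denote by $L_x$ the leaf through $x$, by $\mathcal V_x$ its tangent space and by $\mathcal H_x$ its normal space at $x$. Both are regarded as linear subspaces of $V$. We have $x\in\mathcal H_x$, since the leaves lie in spheres. A line which is perpendicular to one leaf is perpendicular to all leaves it meets, so that
$$y\in\mathcal H_x\iff x\in\mathcal H_y .$$

From now on $d$ is the maximal dimension of a leaf. A point is *regular* if its leaf has dimension $d$, and *singular* otherwise. The dimension of the leaves is lower semicontinuous and the regular points are open and dense. Near a regular point the foliation is given by a Riemannian submersion.

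A function is *basic* if it is constant on the leaves. We denote by $\operatorname{Av}f$ the function whose value at $x$ is the mean of $f$ over $L_x$. We will use the following two results.

**Theorem (Lytchak and Radeschi [LR])** *The operator $\operatorname{Av}$ preserves the homogeneous polynomials of each degree and commutes on them with the Laplacian $\Delta$ of $V$. The algebra of basic polynomials has finitely many generators, and these form a map $\rho:V\to\mathbb R^r$ whose fibres are the leaves.*

**Slice Theorem ([Mo], Ch. 6, and [MR1])** *For each $z\in V$ there is a singular Riemannian foliation $\mathcal F_z$ of $\mathcal H_z$, invariant under the homotheties with centre $z$, whose leaves near $z$ are the components of the intersections of $\mathcal H_z$ with the leaves of $\mathcal F$. Its leaf through a point $y$ near $z$ has dimension $\dim L_y-\dim L_z$. Its point leaves form an affine subspace $z+\mathcal H_z^0$. The points near $z$ whose leaves have the same dimension as $L_z$ form a submanifold with tangent space $\mathcal V_z\oplus\mathcal H^0_z$ at $z$.*

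For a basic polynomial $f$ let $D_f$ be the derivative along $\nabla f$. With the sign convention $\Delta=\operatorname{tr}\operatorname{Hess}$ we have
$$2D_fg=\Delta(fg)-f\Delta g-g\Delta f .$$
Hence $D_f$ commutes with $\operatorname{Av}$. In particular $\langle\nabla f,\nabla g\rangle$ is basic if $f$ and $g$ are.

Let $V^\circ$ be the set of points at which $d\rho$ has maximal rank. We call its points and leaves *principal*. The set $V^\circ$ is saturated and Zariski open, and it consists of regular points. For $x\in V^\circ$ we have $\mathcal V_x=\ker d\rho_x$, and $\mathcal H_x$ is the set of gradients of basic polynomials at $x$. The projection $\pi:V^\circ\to V^\circ/\mathcal F$ is a Riemannian submersion.

**Lemma 2.1** *Let $x,x'$ lie on the same principal leaf. Then $\nabla f(x)\mapsto\nabla f(x')$, for basic polynomials $f$, defines an isometry $h:\mathcal H_x\to\mathcal H_{x'}$. It satisfies $h(x)=x'$ and $h(y)\in L_y$ for all $y\in\mathcal H_x$. In particular $x\mapsto x+\nabla f(x)$ maps each principal leaf into a leaf.*

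**Proof:** The map $h$ is the isometry with $d\pi\circ h=d\pi$. Since $|x|^2$ is basic, $h(x)=x'$. For small $t$ the points $x+t\nabla f(x)$ and $x'+t\nabla f(x')$ have the same image under $\pi$ and hence under $\rho$. As $\rho$ is polynomial, they have the same image under $\rho$ for all $t$. ∎

**Lemma 2.2** *Let $T$ be a symmetric endomorphism such that $\langle Tx,x\rangle$ is basic. Then $e^{tT}$ permutes the leaves and preserves $V^\circ$, and each sum of eigenspaces of $T$ is saturated.*

**Proof:** The derivative along the vector field $Tx$ preserves the basic polynomials of each degree. Hence so does composition with $e^{tT}$, which gives the first statement. Applying this derivative repeatedly to $\langle Tx,x\rangle$ shows that all $\langle T^jx,x\rangle$ are basic. Therefore the squared distance to a sum of eigenspaces is basic. ∎

**Lemma 2.3** *Let $V_0$ be a saturated subspace and $V_1=V_0^\perp$. Write the points of $V$ as $(y,w)$ with $y\in V_0$ and $w\in V_1$.*

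*(i) $V_1$ is saturated. If $f$ is a basic polynomial, so is $f(ay,bw)$ for all $a,b\in\mathbb R$. In particular the projection onto $V_1$ maps leaves into leaves.*

*(ii) For $w\in V_1$ and $u\in\mathcal V_w$ there is an endomorphism $S$ of $V_0$ with $d\rho_{(y,w)}(Sy,u)=0$ for all $y\in V_0$.*

*(iii) If $(y,w)\in V^\circ$, then $\dim(\mathcal V_{(y,w)}\cap V_0)=d-\dim L_w$.*

**Proof:** (i) The distance $|w|$ to $V_0$ is basic, and hence so is $|y|$. Lemma 2.2 gives the statement for $a,b>0$. It follows for all $a,b$ because $f$ is a polynomial.

(ii) Let $Y=(Y_0,Y_1)$ be a smooth vector field tangent to the leaves with $Y(0,w)=(0,u)$. It annihilates the basic map $\rho(y/\varepsilon,w)$. Evaluating at $(\varepsilon y,w)$ gives
$$d\rho_{(y,w)}\big(\varepsilon^{-1}Y_0(\varepsilon y,w),\,Y_1(\varepsilon y,w)\big)=0 .$$
Now let $\varepsilon\to0$ and take $S=\partial_yY_0(0,w)$.

(iii) By (i) and (ii) the projection onto $V_1$ maps $\mathcal V_{(y,w)}$ onto $\mathcal V_w$. ∎

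## 3. Riemannian submersions of large type

This section is purely local. Let $V$ be a real Hilbert space of finite or infinite dimension, $U\subset V$ an open set and $\pi:U\to B$ a Riemannian submersion whose fibres have finite dimension $d$. We again write $\mathcal V_x$ and $\mathcal H_x$ for the vertical and the horizontal space at $x$.

Let $x(s)$ be a curve in a fibre with $x(0)=x$ and $\dot x(0)=v$, and let $h_s:\mathcal H_x\to\mathcal H_{x(s)}$ be the isometry with $d\pi\circ h_s=d\pi$. The derivative
$$B_v=\tfrac{d}{ds}\big|_{s=0}\,h_s:\ \mathcal H_x\to V$$
depends linearly on $v\in\mathcal V_x$. For small $y\in\mathcal H_x$ the curve $x(s)+h_sy$ stays in one fibre. Comparing dimensions we get
$$\mathcal V_{x+y}=\{v+B_vy\mid v\in\mathcal V_x\}.\tag{3.1}$$

Let $A_v:\mathcal H_x\to\mathcal H_x$ be the horizontal component of $B_v$. It is skew symmetric, because the $h_s$ are isometries. Up to sign it is the component of the O'Neill tensor in the direction $v$ (cf. [HLO], Lemma 3.1).

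**Definition** The *type* of $\pi$ at $x$ is the smallest rank of $A_v$ for $v\in\mathcal V_x\setminus\{0\}$. It is $\infty$ if $d=0$.

**Theorem 3.1** *Let $\pi$ have type at least $3d$ at $x$. Let $\pi':U'\to B$ be any Riemannian submersion from an open subset of a Hilbert space $V'$ to the same base, and let $\pi'(x')=\pi(x)$. Then there is an affine isometric embedding $\Phi:V\to V'$ with $\Phi(x)=x'$ and $\pi'\circ\Phi=\pi$ near $x$.*

We prepare the proof with three lemmas. If $\pi(p)=\pi'(p')$, we call the isometry $\varphi:\mathcal H_p\to\mathcal H'_{p'}$ with $d\pi'\circ\varphi=d\pi$ the *canonical* one.

**Lemma 3.2** *Let $\varphi:\mathcal H_p\to\mathcal H'_{p'}$ be canonical and $\xi\in\mathcal H_p$. Assume that the segments from $p$ to $q=p+\xi$ and from $p'$ to $q'=p'+\varphi\xi$ lie in $U$ and $U'$. Then $\pi(q)=\pi'(q')$, and the canonical isometry $\mathcal H_q\to\mathcal H'_{q'}$ agrees with $\varphi$ on $\mathcal H_p\cap\mathcal H_q$.*

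**Proof:** The two segments are horizontal lifts of the same geodesic, so $\pi(q)=\pi'(q')$. Let $\eta\in\mathcal H_p\cap\mathcal H_q$. The same argument applied to $\xi+t\eta$ gives $\pi(q+t\eta)=\pi'(q'+t\varphi\eta)$ for small $t$. Hence
$$d\pi'_{q'}(\varphi\eta)=d\pi_q(\eta).$$
Since $\eta$ is horizontal at $q$, the right hand side has length $|\eta|=|\varphi\eta|$. Therefore $\varphi\eta$ is horizontal at $q'$. ∎

The next lemma is a form of a known count for locally linearly dependent operators (cf. [BS]).

**Lemma 3.3** *Let $\pi$ have type at least $3d$ at $x$. Let $K\subset\mathcal H_x$ be a closed subspace of codimension at most $d$ and $E\subset\mathcal H_x$ a subspace of dimension at most $d$. Then the set of $y\in K$ such that $A_vy\notin E$ for all $v\ne0$ is open and dense in $K$.*

**Proof:** The set is defined by the non-vanishing of a Gram determinant, which is a polynomial in $y$. So it suffices to show that it is not empty.

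For each $v\neq0$ the map $K\to\mathcal H_x/E$ induced by $A_v$ has rank at least $3d-2d=d$. By compactness of the unit sphere of $\mathcal V_x$, this remains true on some finite dimensional subspace $K_0\subset K$. The pairs $([v],y)\in P(\mathcal V_x)\times K_0$ with $A_vy\in E$ then form a real algebraic set of dimension at most $(d-1)+(\dim K_0-d)$. Such a set does not project onto $K_0$. ∎

For $y\in\mathcal H_x$ we put
$$A(y)=\{A_vy\mid v\in\mathcal V_x\},\qquad K_y=\mathcal H_x\cap A(y)^\perp .$$
By skew symmetry, $z\in K_y$ if and only if $y\in K_z$. For small $y$, (3.1) shows that $K_y=\mathcal H_x\cap\mathcal H_{x+y}$. If moreover $\dim A(y)=d$, then $\mathcal V_x\cap\mathcal V_{x+y}=0$, that is
$$\mathcal H_x+\mathcal H_{x+y}=V.\tag{3.2}$$

**Lemma 3.4** *Let $y\in\mathcal H_x$ be small with $\dim A(y)=d$, and let $\Omega$ be a neighbourhood of $x+y$ in $x+\mathcal H_x$. Then the affine spaces $z+\mathcal H_z$, $z\in\Omega$, cover a neighbourhood of $x+y$ in $V$.*

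**Proof:** By (3.2), for $w$ near $x+y$ the affine space $w+\mathcal H_w$ meets $x+\mathcal H_x$ in a point $z$ near $x+y$. The segment from $w$ to $z$ is horizontal, so $w\in z+\mathcal H_z$. ∎

**Proof of Theorem 3.1:** We take $x$ and $x'$ as origins. We may assume that $U$ and $U'$ are balls about them of the same radius, so small that (3.1) holds in $U$. Let $\mathcal H=\mathcal H_0$, and let $\varphi_0$ be the canonical isometry at the origins.

(i) For $y\in\mathcal H\cap U$ let $\varphi_y:\mathcal H_y\to\mathcal H'_{\varphi_0y}$ be the canonical isometry. We have $y\in\mathcal H_y$. By Lemma 3.2, $\varphi_y=\varphi_0$ on $K_y=\mathcal H\cap\mathcal H_y$, and in particular $\varphi_yy=\varphi_0y$. Applying Lemma 3.2 with $p=y$ we get
$$\pi'(\varphi_yw)=\pi(w)\qquad\text{for } w\in\mathcal H_y\cap U.\tag{3.3}$$
If $z\in K_y\cap U$, then $\varphi_yz=\varphi_0z$, and the same lemma gives
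$$\varphi_y=\varphi_z\quad\text{on }\mathcal H_y\cap\mathcal H_z.\tag{3.4}$$

(ii) Let $\mathcal H^\circ$ be the set of $y\in\mathcal H\cap U$ with $\dim A(y)=d$. It is open in $\mathcal H$, and it is not empty by Lemma 3.3. For $y\in\mathcal H^\circ$, by (3.2) there is a unique linear map $\Phi_y:V\to V'$ which equals $\varphi_0$ on $\mathcal H$ and $\varphi_y$ on $\mathcal H_y$. It depends smoothly on $y$.

We call $y,z\in\mathcal H^\circ$ *adjacent* if $z\in K_y$ and $A(y)\cap A(z)=0$. In that case (3.1) shows that $\mathcal V_0\cap(\mathcal V_y+\mathcal V_z)=0$. Equivalently, $\mathcal H+(\mathcal H_y\cap\mathcal H_z)=V$. From (3.4) we conclude that $\Phi_y=\Phi_z$ whenever $y$ and $z$ are adjacent.

(iii) We claim that $\Phi_y$ is locally constant. Fix $y\in\mathcal H^\circ$. By Lemma 3.3 there is a point $z_1\in K_y$ adjacent to $y$. By the same lemma there is a second point $z_2\in K_y$ adjacent to $y$ with $A(z_1)\cap A(z_2)=0$.

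The subspace $K_{z_i}$ contains $y$, and all its points near $y$ are adjacent to $z_i$. Hence the derivative of $\Phi$ at $y$ vanishes on $K_{z_1}$ and on $K_{z_2}$. These two subspaces span $\mathcal H$, because $A(z_1)\cap A(z_2)=0$. This proves the claim.

(iv) Choose $y_0\in\mathcal H^\circ$ and put $\Phi=\Phi_{y_0}$. By (iii) and Lemma 3.4, each $w$ in some neighbourhood $O$ of $y_0$ in $V$ lies in a space $\mathcal H_y$ with $\Phi_y=\Phi$. Thus $|\Phi w|=|w|$, and $\pi'(\Phi w)=\pi(w)$ by (3.3). It follows that $\Phi$ is an isometric embedding and that $\pi'\circ\Phi=\pi$ on $O$.

For $w\in O$, comparing lengths as in Lemma 3.2 shows that $\Phi$ restricts to the canonical isometry on $\mathcal H_w$. Therefore $\pi'\circ\Phi=\pi$ holds on $(w+\mathcal H_w)\cap U$ as well.

Finally let $u$ be near $0$, and let $w$ be the sum of $u$ and the projection of $y_0$ to $\mathcal H_u$. Then $w\in O$ and $u\in w+\mathcal H_w$. Hence $\pi'\circ\Phi=\pi$ near $0$. ∎

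**Remark:** Taking $\pi'=\pi$, we see that the fibre through $x$ is locally an orbit of isometries which preserve all nearby fibres, at least if $\dim V<\infty$. It is asked in [HLO], Section 5, whether all Riemannian submersions of a Hilbert space onto finite dimensional manifolds arise from groups. Theorem 3.1 concerns the opposite case of finite dimensional fibres and does not touch that question.

## 4. Foliations of small type

We return to a foliation $\mathcal F$ of a finite dimensional space $V$. By its type at a principal point we mean that of $\pi:V^\circ\to V^\circ/\mathcal F$. For a subspace $P\subset V$, saturated or not, let $d(P)$ be the maximal dimension of a leaf through a point of $P$. The goal of this section is the following result.

**Proposition 4.1** *If $\mathcal F$ has type less than $3d$ at some principal point, then there is a saturated subspace $V'\neq0$ with*
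$$\dim V'<5d\,\big(d-d(V'^\perp)\big).$$

It is the combination of the next three lemmas.

**Lemma 4.2** *If $\mathcal F$ has type less than $3d$ at $x\in V^\circ$, then there is a subspace of $V$ of codimension less than $5d$ which consists of singular points.*

**Proof:** Choose $v\neq0$ with $\operatorname{rank}A_v<3d$. The vertical component of $B_v$ has rank at most $d$, and $\mathcal H_x$ has codimension $d$. Hence $\ker B_v\subset\mathcal H_x$ has codimension less than $5d$ in $V$.

Suppose that $y\in\ker B_v$ is regular. Let $x(s)$ and $h_s$ be as in Section 3. Put $y(s)=h_sy$ and $\xi(s)=h_s(x-y)=x(s)-y(s)$. By Lemma 2.1 the curve
$$s\mapsto y(s)+t\xi(s)=h_s\big(y+t(x-y)\big)$$
lies in one leaf for each $t$. Moreover $\xi(s)$ is perpendicular to the leaf at $y(s)$, because the line through $x(s)$ and $y(s)$ is horizontal.

Near $y$ the foliation is given by a Riemannian submersion. By the above, all $\xi(s)$ for small $s$ have the same image under its differential. Thus $\xi(s)$ is the value at $y(s)$ of a smooth vector field along $L_y$. Since $\dot y(0)=B_vy=0$, we get $\dot\xi(0)=0$. Hence $v=\dot y(0)+\dot\xi(0)=0$, a contradiction. ∎

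**Lemma 4.3** *Assume that a subspace of codimension less than $5d$ consists of singular points. Then there are a subspace $E\subset V$ and an integer $m\geq1$ such that $\dim E<5dm$ and*
$$\dim(\mathcal V_x\cap E)\ge m\qquad\text{for all }x\in V^\circ .$$

**Proof:** Consider the subspaces $P$ with
$$\operatorname{codim}P<5d\,(d-d(P)).$$
By assumption there is one. Choose one for which $m=d-d(P)$ is maximal. Then $m\ge1$, and we put $E=P^\perp$.

Let $x\in V^\circ$. The subspace $P\cap\mathcal H_x$ has codimension less than $5d(m+1)$. By the maximality of $m$ it contains a point $z$ with $\dim L_z=d-m$. By semicontinuity, the leaves through the points of $P$ near $z$ all have this dimension. The Slice Theorem therefore gives
$$P\subset\mathcal V_z\oplus\mathcal H_z^0 .$$

Since $z\in\mathcal H_x$, we have $x\in\mathcal H_z$. The points $x_t=z+t(x-z)$ are principal for all but finitely many $t$. So for small $t>0$ the tangent space $W$ of the leaf of $\mathcal F_z$ at $x_t$ has dimension $m$. It does not depend on $t$, by the invariance of $\mathcal F_z$ under homotheties.

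The space $W$ lies in $\mathcal H_z$. It is perpendicular to $\mathcal H_z^0$, because the distance to each point leaf is constant on the leaves of $\mathcal F_z$. Hence $W\subset E$. Finally $d\rho_{x_t}(W)=0$ for small $t>0$ and hence for all $t$. For $t=1$ this says that $W\subset\mathcal V_x$. ∎

The subspace $E$ need not be saturated. We correct this by averaging, and then pass to a limit as in the Hilbert–Mumford criterion. For a symmetric endomorphism $S$ and a subspace $W$ we write $\operatorname{tr}_WS$ for the trace of the quadratic form $\langle Sx,x\rangle$ on $W$.

**Lemma 4.4** *Let $\lambda>0$, and let $E$ be a subspace with $\dim E<\lambda m$ and $\dim(\mathcal V_x\cap E)\ge m$ for all $x\in V^\circ$. Then there is a saturated subspace $V'\neq0$ with $\dim V'<\lambda\,(d-d(V'^\perp))$.*

**Proof:** Let $\Pi$ be the orthogonal projection onto $E$ and $q(x)=\langle\Pi x,x\rangle$. Define the symmetric endomorphism $T$ by
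$$\langle Tx,x\rangle=\operatorname{Av}q(x).$$
Then $T\ge0$. Moreover $\operatorname{tr}T=\dim E$, because $\operatorname{Av}$ commutes with $\Delta$.

We first show that
$$\operatorname{tr}_{\mathcal V_x}T\ge m\qquad\text{for all }x\in V^\circ.\tag{4.1}$$
If $f$ is a basic polynomial, then so is $g=|\nabla f|^2$, and
$$2\langle\Pi\nabla f,\nabla f\rangle=D_f^2q-\tfrac12D_gq .$$
The same formula holds for $T$ and $\operatorname{Av}q$ in place of $\Pi$ and $q$. Since $D_f$ and $D_g$ commute with $\operatorname{Av}$, it follows that
$$\operatorname{Av}\langle\Pi\nabla f,\nabla f\rangle=\langle T\nabla f,\nabla f\rangle .$$
Choose basic polynomials whose gradients form an orthonormal basis of $\mathcal H_x$. They then form an orthonormal basis of the normal space at each point of $L_x$. Summing over them and subtracting from $\operatorname{tr}\Pi=\operatorname{tr}T$, we find that $\operatorname{tr}_{\mathcal V_x}T$ is the mean of $\operatorname{tr}_{\mathcal V_y}\Pi$ over $y\in L_x$. As $\operatorname{tr}_{\mathcal V_y}\Pi\ge\dim(\mathcal V_y\cap E)\ge m$, this proves (4.1).

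Let $\theta_1>\dots>\theta_l\ge0$ be the eigenvalues of $T$, and put $\theta_{l+1}=0$. Let $W_i$ be the sum of the eigenspaces for $\theta_1,\dots,\theta_i$. It is saturated by Lemma 2.2. Choose $x\in V^\circ$ whose projection to each $W_i^\perp$ lies on a leaf of dimension $d(W_i^\perp)$. This is possible because these conditions are open and dense. By Lemma 2.3 (iii),
$$m_i:=\dim(\mathcal V_x\cap W_i)=d-d(W_i^\perp).$$

By Lemma 2.2, $e^{-tT}\mathcal V_x$ is the tangent space of a principal leaf for each $t$. As $t\to\infty$, it converges to the direct sum over $i$ of the projections of $\mathcal V_x\cap W_i$ to the eigenspace for $\theta_i$. The $i$-th summand has dimension $m_i-m_{i-1}$, where $m_0=0$. Passing to the limit in (4.1) gives
$$m\le\sum_i\theta_i(m_i-m_{i-1})=\sum_i(\theta_i-\theta_{i+1})\,m_i .$$
On the other hand
$$\dim E=\operatorname{tr}T=\sum_i(\theta_i-\theta_{i+1})\dim W_i .$$
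Therefore
$$\sum_i(\theta_i-\theta_{i+1})(\lambda m_i-\dim W_i)\ge\lambda m-\dim E>0 .$$
The coefficients $\theta_i-\theta_{i+1}$ are non-negative, so $\dim W_i<\lambda m_i$ for some $i$. We take $V'=W_i$. ∎

Proposition 4.1 follows from the three lemmas with $\lambda=5d$.

## 5. The homogeneity theorem

**Proposition 5.1** *If $\mathcal F$ has type at least $3d$ at all principal points, then $\mathcal F$ is homogeneous.*

**Proof:** Let $G=\{g\in O(V)\mid\rho\circ g=\rho\}$. This is the compact group of all isometries which preserve each leaf.

Let $x,x'$ lie on the same principal leaf. Theorem 3.1 with $\pi'=\pi$ gives an affine isometry $\Phi$ of $V$ with $\Phi(x)=x'$ and $\rho\circ\Phi=\rho$ near $x$. This is an identity between polynomials, so it holds on all of $V$. In particular $\Phi(0)=0$, and $\Phi\in G$.

Thus every principal leaf is an orbit of $G$. Leaves and orbits both depend continuously on their points in the Hausdorff distance, and $V^\circ$ is dense. Hence every leaf is an orbit. ∎

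**Theorem 5.2** *An irreducible foliation of $V$ with $\dim V\ge5d^2$ has type at least $3d$ at all principal points and is homogeneous.*

**Proof:** If the type were smaller at some principal point, the subspace $V'$ of Proposition 4.1 would be $V$, and we would get $\dim V<5d^2$. The rest follows from Proposition 5.1. ∎

**Remarks:**

(i) The proof only uses that $\mathcal F$ has no saturated subspace $V'\ne0$ of dimension less than $5d^2$.

(ii) By Lemma 4.2 and Proposition 5.1, a foliation whose singular set has codimension at least $5d$ is homogeneous, whether it is irreducible or not. If all leaves in the sphere have dimension $d$, this applies as soon as $\dim V\ge5d$. In that range and for closed leaves it recovers the results of [GG], [W] and [LW] without any topological argument.

The theorem passes to projective spaces through the Hopf fibration.

**Corollary 5.3** *Let $\mathbb K=\mathbb C$ or $\mathbb H$ and $a=\dim_{\mathbb R}\mathbb K$. Let $\mathcal F$ be a singular Riemannian foliation of $\mathbb KP^n$ with closed leaves of dimension at most $d$, such that no proper projective subspace is saturated. If $a(n+1)\ge5(d+a-1)^2$, then the leaves are the images under the Hopf map of the orbits of an orthogonal representation on $\mathbb K^{n+1}$.*

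**Proof:** The preimages of the leaves define a foliation of $\mathbb K^{n+1}$ with leaves of dimension at most $d+a-1$. Its saturated subspaces are $\mathbb K$-linear, so it is irreducible. ∎

In Theorem 3.1 the second submersion is arbitrary. This allows us to compare different foliations.

**Theorem 5.4** *Let $\mathcal F$ and $\mathcal F'$ be irreducible foliations of spaces $V$ and $V'$ of dimension at least two, with $\dim V\ge5d^2$ and $\dim V'\ge5d'^2$. Let $\iota$ be an isometry between non-empty open subsets of the leaf spaces of their unit spheres. Then there is a linear isometry $\Phi:V\to V'$ which carries $\mathcal F$ to $\mathcal F'$ and induces $\iota$ on a non-empty open set. If $\iota$ is defined on the whole leaf space, then $\Phi$ induces $\iota$ everywhere.*

**Proof:** We extend $\iota$ to the cones by homotheties. The principal leaves are open and dense, so we may restrict $\iota$ to a Riemannian isometry from an open subset of $V^\circ/\mathcal F$ to one of $V'^\circ/\mathcal F'$.

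By Theorems 5.2 and 3.1 there is an affine isometric embedding $\Phi:V\to V'$ with $\pi'\circ\Phi=\iota\circ\pi$ on an open set $O$. Since $|\Phi w|=|w|$ on $O$, the map $\Phi$ is linear. Exchanging the roles of the two foliations shows that $\dim V=\dim V'$, so $\Phi$ is bijective.

By Theorem 5.2 the leaves of $\mathcal F$ are the orbits of a compact group $G$. For $X$ in its Lie algebra, the derivative of $\rho'\circ\Phi$ along the vector field $Xw$ vanishes on $O$ and hence on $V$. So $\Phi$ maps leaves into leaves. The same holds for $\Phi^{-1}$, which proves the first statement.

Shortest curves in the leaf space of a sphere do not branch. Hence two isometries of it which agree on a non-empty open set are equal. This gives the last statement. ∎

## 6. Reducible foliations

Let $\mathcal F_0$ be a foliation of $V_0$, and let $G\subset SO(V_0)\times SO(V_1)$ be a compact connected group whose action on $V_0$ permutes the leaves of $\mathcal F_0$. Then the sets $G\cdot(L_0\times\{w\})$, with $L_0\in\mathcal F_0$ and $w\in V_1$, form a foliation of $V_0\oplus V_1$. We say that it is obtained by *twisting $\mathcal F_0$ with $G$*.

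For example, let $\mathcal F_0$ be the Hopf fibration on $\mathbb R^{16}$ and $G=\mathrm{Spin}(9)$. Let $V_1$ be any representation of $G$ with finite principal isotropy groups. The twisted foliation has $d=43$, and $\dim V_1$ can be arbitrarily large. It is not homogeneous, because its slice at a principal point of $V_1$ is the product of the inhomogeneous foliation $\mathcal F_0$ with a trivial one.

**Theorem 6.1** *Every foliation $\mathcal F$ of $V$ is obtained by twisting a foliation $\mathcal F_0$ of a saturated subspace $V_0$ with a compact connected group. If $d$ and $d_0\le d$ are the maximal dimensions of the leaves of $\mathcal F$ and $\mathcal F_0$, then one can achieve $\dim V_0\le5dd_0$.*

**Proof:**

(i) If $\mathcal F$ has type less than $3d$ at some principal point, we take $V'$ from Proposition 4.1 and pass to the foliation of $V'^\perp$. Its leaves have smaller dimension. We repeat this as long as possible and arrive at a saturated subspace $V_1$ whose foliation has type at least $3d_1$ at all its principal points, where $d_1=d(V_1)$. We denote the set of these points by $V_1^\circ$.

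The complement $V_0=V_1^\perp$ is saturated. Adding the inequalities of Proposition 4.1 gives
$$\dim V_0\le5d\,(d-d_1).$$
By Proposition 5.1 the leaves in $V_1$ are the orbits of a compact connected group $G_1$. Let $\mathfrak g_1$ be its Lie algebra.

(ii) We prove the following claim. *Let $(y,w)\in V^\circ$ with $w\in V_1^\circ$. Let $X\in\mathfrak g_1$ and $a\in V_0$ be such that $(a,Xw)\in\mathcal V_{(y,w)}$. Then*
$$d\rho_{(y,w')}(a,Xw')=0\qquad\text{for all }w'\in V_1.\tag{6.1}$$

First let $w'\in\mathcal H_w\cap V_1$. Then $w'=w+\nabla f(w)$ for a basic polynomial $f$ on $V_1$. By Lemma 2.3 (i), $f$ is also basic as a polynomial on $V$. By Lemma 2.1 the map $\operatorname{id}+\nabla f$ sends the leaf through $(y,w)$ into the leaf through $(y,w')$. As $\nabla f$ is $G_1$-equivariant, the differential of this map sends $(a,Xw)$ to $(a,Xw')$. This proves (6.1) for such $w'$.

If $w'$ is moreover close to $w$, the assumptions of the claim hold again at $(y,w')$. Hence (6.1) holds on $\mathcal H_{w'}\cap V_1$. By Lemmas 3.3 and 3.4, applied in $V_1$, these subspaces cover a non-empty open subset of $V_1$. Since (6.1) is polynomial in $w'$, the claim follows.

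(iii) Fix $w\in V_1^\circ$ such that $(y,w)\in V^\circ$ for some $y$, and hence for a dense set of $y\in V_0$. Given $X\in\mathfrak g_1$, let $S$ be the endomorphism of Lemma 2.3 (ii) for $u=Xw$. By (6.1) the linear vector field $(y,w')\mapsto(Sy,Xw')$ annihilates $\rho$. Its flow therefore preserves each leaf, and in particular consists of isometries.

Let $G$ be the identity component of the group of all isometries which preserve each leaf of $\mathcal F$. It preserves $V_0$ and $V_1$. We have just seen that it is transitive on each leaf in $V_1$.

(iv) The slice $\mathcal H_w$ contains $V_0\times\{w\}$. A leaf of $\mathcal F$ which meets $V_0\times\{w\}$ projects into $L_w$, and $w$ is an isolated point of $L_w\cap\mathcal H_w$. Hence $V_0\times\{w\}$ is a union of leaves of the slice foliation $\mathcal F_w$.

Let $\mathcal F_0$ be the resulting foliation of $V_0$. By Lemma 2.3 (i) its leaves are the components of the sets $\{y\mid(y,w)\in L\}$, $L\in\mathcal F$. Their maximal dimension is $d_0=d-d_1$, so that $\dim V_0\le5dd_0$.

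Let $L_0\in\mathcal F_0$. If $L_0\times\{w\}\subset V^\circ$, then (6.1) with $X=0$ shows that $L_0\times\{w'\}$ lies in a single leaf of $\mathcal F$ for each $w'\in V_1$. By continuity this holds for every $L_0$.

Now let $g=(g_0,g_1)\in G$. Then $g_0L_0\times\{w\}=g\,(L_0\times\{g_1^{-1}w\})$ lies in a leaf of $\mathcal F$, and so $g_0L_0$ lies in a leaf of $\mathcal F_0$. The same applies to $g^{-1}$. Thus $G$ permutes the leaves of $\mathcal F_0$.

(v) By (iv), each set $G\cdot(L_0\times\{w'\})$ lies in a leaf $L$ of $\mathcal F$. Assume that $\dim L_0=d_0$ and $w'\in V_1^\circ$. Then the map
$$G\times L_0\to L,\qquad(g,y)\mapsto g(y,w'),$$
has rank at least $d_0+d_1=d$ everywhere. Its image is therefore open and compact in the connected manifold $L$, and equals $L$.

So $\mathcal F$ and the twisted foliation have the same leaves through a dense set of points. By continuity in the Hausdorff distance they coincide. ∎

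**Remark:** If $\mathcal F_0$ is homogeneous, then so is $\mathcal F$, since the isometries which preserve each leaf of $\mathcal F_0$ act on $V$ preserving each leaf of $\mathcal F$. Together with [R1] this shows that every inhomogeneous foliation with leaves of dimension at most $d$ is obtained by twisting an inhomogeneous foliation with $4\le d_0\le d$ of a space of dimension at most $5dd_0$.

## References

[A] Allendoerfer, C.B., *Rigidity for spaces of class greater than one*, Amer. J. Math. **61** (1939), 633–644

[BS] Brešar, M. and Šemrl, P., *On locally linearly dependent operators and derivations*, Trans. Amer. Math. Soc. **351** (1999), 1257–1275

[FKM] Ferus, D., Karcher, H. and Münzner, H.F., *Cliffordalgebren und neue isoparametrische Hyperflächen*, Math. Z. **177** (1981), 479–502

[GG] Gromoll, D. and Grove, K., *The low-dimensional metric foliations of Euclidean spheres*, J. Differential Geometry **28** (1988), 143–156

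[GL] Gorodski, C. and Lytchak, A., *On orbit spaces of representations of compact Lie groups*, J. Reine Angew. Math. **691** (2014), 61–100

[HL] Heintze, E. and Liu, X., *Homogeneity of infinite dimensional isoparametric submanifolds*, Ann. of Math. **149** (1999), 149–181

[HLO] Heintze, E., Liu, X. and Olmos, C., *Isoparametric submanifolds and a Chevalley-type restriction theorem*, Integrable systems, geometry, and topology, AMS/IP Stud. Adv. Math. **36** (2006), 151–190

[LMR] Lin, S., Mendes, R.A.E. and Radeschi, M., *Manifold submetries from compact homogeneous spaces*, arXiv:2512.16606

[LR] Lytchak, A. and Radeschi, M., *Algebraic nature of singular Riemannian foliations in spheres*, J. Reine Angew. Math. **744** (2018), 265–273

[LW] Lytchak, A. and Wilking, B., *Riemannian foliations of spheres*, Geom. Topol. **20** (2016), 1257–1274

[Me] Mendes, R.A.E., *Lifting isometries of orbit spaces*, Bull. London Math. Soc. **53** (2021), 1621–1626

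[Mo] Molino, P., *Riemannian foliations*, Progress in Mathematics **73**, Birkhäuser 1988

[MR1] Mendes, R.A.E. and Radeschi, M., *A slice theorem for singular Riemannian foliations, with applications to smooth basic functions*, Trans. Amer. Math. Soc. **371** (2019), 4931–4949

[MR2] Mendes, R.A.E. and Radeschi, M., *Singular Riemannian foliations and their quadratic basic polynomials*, Transform. Groups **25** (2020), 251–277

[O] Olmos, C., *Isoparametric submanifolds and their homogeneous structures*, J. Differential Geometry **38** (1993), 225–234

[R1] Radeschi, M., *Low dimensional singular Riemannian foliations in spheres*, PhD thesis, University of Pennsylvania 2012

[R2] Radeschi, M., *Clifford algebras and new singular Riemannian foliations in spheres*, Geom. Funct. Anal. **24** (2014), 1660–1682

[Th] Thorbergsson, G., *Isoparametric foliations and their buildings*, Ann. of Math. **133** (1991), 429–446

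[W] Wilking, B., *Index parity of closed geodesics and rigidity of Hopf fibrations*, Invent. Math. **144** (2001), 281–295
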